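\documentclass{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\gap}{\mathsf{gap}}
\newcommand{\sw}[1]{\lVert #1\rVert^{\mathsf{SW}}_{\psi}}

\title{Contraction and uniform load bounds for greedy allocation on the cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study greedy two-choice allocation on a cycle of $n$ bins, where each ball picks a random edge and joins its less loaded endpoint. The gap between the largest and smallest loads has been conjectured to be of order $\sqrt n$, while the best upper bound known to us is $O(n\log n)$. We prove that after any number $m\ge n$ of balls the gap is of order $\min\{(m/n)^{1/4},\sqrt n\}$, up to a polylogarithmic factor. The proof shows that a perturbation of the loads evolves by neighbor averaging and decays when measured against a sliding window norm borrowed from the analysis of isotonic regression.
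\end{abstract}

\section{Introduction}

The two-choice rule is a basic tool for spreading jobs over servers without central coordination. In its graphical version the servers, or bins, are the vertices of a graph, and each job may use only the two ends of one random edge. We take the graph to be the cycle $\Z_n$. All bins start empty. Each ball picks one of the $n$ edges $\{i,i+1\}$ uniformly at random and goes to the endpoint with the smaller load, with ties broken by a fair coin. We write $X^{(m)}\in\Z^n$ for the loads after $m$ balls, and measure imbalance by
\[
\gap(x)=\max_i x_i-\min_i x_i .
\]

The gap is hard to bound because the rule sees only the sign of a load difference. Inside a stretch where the loads are strictly increasing, all bins receive balls at the same rate, however steep the stretch is. Any restoring effect has to come from random fluctuations that create ties.

In this paper we determine the gap up to logarithmic factors. In particular, we show that
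\[
c\sqrt n\;\le\;\E\,\gap(X^{(m)})\;\le\;\sqrt n\,(\log n)^{O(1)}\qquad\text{for all }m\ge n^3 .
\]
Our contraction step parallels an idea of Yang and Barber \cite{YB}. They write isotonic projection as a limit of local corrections, and show that each correction acts on the \emph{difference} of two inputs by partially averaging two neighboring entries. Averaging at the end of a window of indices turns it into an equal mixture of a longer and a shorter window, and this yields a contraction in their sliding window norm. We find the same structure in greedy allocation, where the mixture is realized by a randomly moving window. We then make the contraction quantitative, so that it controls the accumulated effect of all past balls.

\subsection{Background}
On the complete graph, the largest load exceeds the average by only $O(\log\log n)$. This was shown for $m=n$ by Azar et al.\ \cite{ABKU}, and for all $m$ by Berenbrink et al.\ \cite{BCSV}. Kenthapadi and Panigrahy \cite{KP} introduced the graphical model. Peres, Talwar and Wieder \cite{PTW} bounded the gap by $O(\beta^{-1}\log n)$, uniformly in $m$, on regular graphs of conductance $\beta$. This is sharp for expanders. For the cycle it gives $O(n\log n)$, and the true order was left open.

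Later work obtained better bounds by changing the process. Alistarh, Nadiradze and Sabour \cite{ANS} proved $O(\sqrt n\log n)$ when the two endpoints average their loads exactly, which makes the dynamics linear. Bansal and Feldheim \cite{BF} designed a non-greedy strategy with a polylogarithmic gap. For the greedy rule on the cycle, simulations point to a gap of order $\sqrt n$, and proving this has been an open problem; see the discussions in \cite{ANS,BF}. The exponents $1/4$ in time and $1/2$ in space are those of the Edwards--Wilkinson model of surface growth \cite{EW}.

Several of our tools come from the study of particle systems. The coupling in Section~\ref{sec:contract} is the basic coupling for deposition models, and the ends of our windows are its second class particles \cite{Bal}. Bounding fluctuations through the response to a perturbation is familiar from gradient interface models \cite{GOS}. The description of ordered particles by independent ones goes back to Harris \cite{Har}. Much of that theory relies on an explicit invariant measure or on a uniformly positive restoring force, and we have neither here.

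\paragraph{Main contributions}
We prove (1) that neighboring loads differ by at most a power of $\log n$, (2) a quantitative sliding window contraction for the greedy dynamics, and (3) upper and lower bounds on the gap that match up to a power of $\log n$, for every $m\ge n$. We know of no earlier upper bound of the form $O(n^{1-\epsilon})$ for the greedy rule on the cycle. The lower bound is the easier half, and we make no claim of priority for it.

\paragraph{Notation}
Throughout, $n$ is sufficiently large, $c$ and $C$ are positive absolute constants that may change between occurrences, and
\[
\lambda=\lceil\log^2 n\rceil,\qquad \mu(s)=\sqrt{\lambda(s+\lambda)} .
\]
An event holds \emph{with overwhelming probability} (w.o.p.) if its failure probability is $O(n^{-A})$ for every fixed $A$, uniformly in all other parameters. Polynomially many such events hold simultaneously w.o.p. We use Freedman's inequality \cite{Fre}, in its continuous-time form \cite{vdG}: if a martingale $M$ has $M(0)=0$, jumps of size at most $1$, and predictable quadratic variation $\langle M\rangle$, then
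\begin{equation}\label{eq:freedman}
\Prob\Big\{\sup_{s\le t}|M(s)|\ge a,\ \langle M\rangle_t\le V\Big\}\le 2\exp\Big(-\frac{a^2}{2V+2a}\Big).
\end{equation}
When $a$ is a fixed positive multiple of $\mu(V)$, the right side is $O(n^{-A})$ for every $A$.

\section{Contractions under greedy allocation}\label{sec:contract}

We call $\{i,i+1\}$ edge $i$, and $u_i=x_{i+1}-x_i$ its \emph{slope}. Let $g(k)$ equal $1$, $\frac12$ or $0$ according as $k>0$, $k=0$ or $k<0$. If balls arrive as a Poisson process of rate $n$, the loads form a Markov chain $x(t)$ in which bin $i$ gains a ball at rate
\begin{equation}\label{eq:rate}
r_i=g(u_i)+1-g(u_{i-1})\in[0,2].
\end{equation}
Conditionally on exactly $m$ arrivals by time $t$, the vector $x(t)$ is distributed as the result of $m$ greedy steps from $x(0)$.

We run all initial conditions on the same randomness. Each edge $i$ carries two independent Poisson clocks of rate one, and each ring carries an independent mark $U$, uniform on $[0,1]$.
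\begin{itemize}
\item When the \emph{left} clock rings, bin $i$ gains a ball if $U<g(u_i)$. This lowers $u_i$ and raises $u_{i-1}$ by one.
\item When the \emph{right} clock rings, bin $i+1$ gains a ball if $U<1-g(u_i)$. This raises $u_i$ and lowers $u_{i+1}$ by one.
\end{itemize}
This construction has the rates \eqref{eq:rate}. The slopes form a Markov chain by themselves, which can be started from any vector in $\Z^n$, even one with a nonzero sum.

\begin{lemma}\label{lem:order}
If two slope processes satisfy $u(0)\le u'(0)$ entrywise, then $u(t)\le u'(t)$ for all $t$.
\end{lemma}
(All lemmas are proved in Appendix~\ref{app:lemmas}.)

A \emph{window} is a set of consecutive bins. It is \emph{proper} if it is neither empty nor the whole cycle. Our first result describes how a perturbation on a window evolves.

\begin{theorem}\label{thm:window}
Start two copies of the process from $x$ and $x+\one_I$, where $I$ is a window, and let $u$ denote the slopes of the first copy. At each time $t$, the copies differ by $\one_{I(t)}$ for a window $I(t)$. While $I(t)=\{a,\dots,b\}$ is proper, $a$ moves by $+1$ and by $-1$ each at rate $p$, and $b$ moves by $+1$ and by $-1$ each at rate $q$, where
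\[
p=\tfrac12\one\{u_{a-1}\in\{-1,0\}\},\qquad q=\tfrac12\one\{u_b\in\{0,1\}\}.
\]
From the first time $\tau$ at which $I(t)$ is not proper, it stays fixed. In particular, $|I(t)|$ is a martingale, and its successive values follow a simple random walk stopped at $\{0,n\}$.
\end{theorem}

\begin{proof}
The copies have equal slopes except on edges $a-1$ and $b$, so only the clocks of these edges can change their difference. On edge $b$ the second copy has slope $u_b-1$, and $g(u_b)-g(u_b-1)=q$. Hence at rate $q$ the left clock adds a ball to bin $b$ in the first copy only, which removes $b$ from the window. Also at rate $q$, the right clock adds a ball to bin $b+1$ in the second copy only, which appends $b+1$ to the window. Edge $a-1$ is treated in the same way, using $g(u_{a-1}+1)-g(u_{a-1})=p$. After time $\tau$ all slopes agree, so the difference no longer changes.
\end{proof}

To see the link with \cite{YB}, let $A_j$ be the matrix that replaces entries $j$ and $j+1$ by their mean. Then $A_b\one_I=\frac12(\one_{I\setminus\{b\}}+\one_{I\cup\{b+1\}})$, and the drift of the difference between the copies is
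\[
2p\,(A_{a-1}-\mathrm{Id})\one_I+2q\,(A_b-\mathrm{Id})\one_I .
\]
Thus the difference evolves by neighbor averaging, at rates set by the current loads.

\section{Decay in the sliding window norm}\label{sec:decay}

Let $\psi>0$ be nondecreasing with $k\mapsto k/\psi(k)$ concave. The sliding window norm of \cite{YB}, written for the cycle, is
\[
\sw{w}=\max_{I\ne\emptyset}\ \frac{\psi(|I|)}{|I|}\Big|\sum_{i\in I}w_i\Big| ,
\]
where the maximum is over windows. Write $P_tx=\E[x(t)\mid x(0)=x]$. The function $k/\psi(k)$ remains concave when given the value $0$ at $k=0$. So Theorem~\ref{thm:window} and Jensen's inequality give a dual form of the sliding window contraction:
\[
\big|\langle w,P_t(x+\one_I)-P_tx\rangle\big|=\big|\E\langle w,\one_{I(t)}\rangle\big|\le\frac{|I|}{\psi(|I|)}\,\sw{w}.
\]
We need the left side to decay in $t$. This requires the window to keep moving, and an end of the window is stuck for as long as the slope there stays away from zero. The next theorem rules out steep slopes. It is the main technical result of the paper, and is proved in Section~\ref{sec:slopes}.

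\begin{theorem}\label{thm:slopes}
Let $\rho$ be an integer with $\lambda^{25}\le\rho\le n^3$, and suppose that $\max_i|u_i(0)|\le\rho$. Then w.o.p.\ $\max_i|u_i(t)|\le 8\lambda^2\rho$ for all $t\le n^9$.
\end{theorem}

With this bound, the contraction becomes strict.

\begin{theorem}\label{thm:decay}
Let $\rho$ be as in Theorem~\ref{thm:slopes}, and set $\kappa=64\lambda^5\rho^2$. Suppose that all slopes of $x$ lie in $[-\rho,\rho]$, and take $I=\{i\}$ in Theorem~\ref{thm:window}. Then $\tau\le n^9$ w.o.p., and
\[
\Prob\{\tau>t\}\le C\sqrt{\kappa/t}\qquad\text{for }0<t\le n^9 .
\]
Consequently, for $\psi(k)=k$, any such $t$, and any $w$ with $\sum_jw_j=0$,
\begin{equation}\label{eq:strict}
\big|\langle w,P_t(x+\e_i)-P_tx\rangle\big|\le \min\big\{1,C\sqrt{\kappa/t}\big\}\,\sw{w}.
\end{equation}
\end{theorem}

\begin{proof}
Let $R=8\lambda^2\rho$, so that $\kappa=\lambda R^2$. Let $\sigma$ be the first time a slope of the first copy leaves $[-R,R]$. We claim that, from any state reached before $\sigma\wedge\tau$, the expected wait until either the window changes or $\sigma$ occurs is at most $CR^2$.

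During this wait the right end $b$ is fixed. While $u_b\ne0$, formula \eqref{eq:rate} shows that $|u_b|$ decreases at rate at least $1$ and increases at rate at most $1$. So $(R+1-|u_b|)^2$ has drift at least $2$, and the wait ends or $u_b$ reaches zero within expected time $(R+1)^2/2$. While $u_b=0$, the window changes at rate at least $2q=1$, and $u_b$ changes at rate at most $4$. Each visit to zero therefore lasts for expected time at most $1$, and ends the wait with probability at least $1/5$. This proves the claim.

By Markov's inequality and the Markov property, a given wait exceeds $\kappa$ with probability at most $Ce^{-c\lambda}$. Also $\sigma>n^9$ w.o.p., by Theorem~\ref{thm:slopes}. Hence w.o.p., if $\tau>t$, the window has made at least $\lfloor t/\kappa\rfloor$ steps without being absorbed. A simple random walk started at $1$ avoids $\{0,n\}$ for $k$ steps with probability at most $C\min\{(k+1)^{-1/2},e^{-ck/n^2}\}$. Since $n^9/\kappa\ge\lambda n^2$, both statements about $\tau$ follow. Finally, $\langle w,\one_{I(t)}\rangle$ vanishes when $\tau\le t$ and is always at most $\sw{w}$ in absolute value, which gives \eqref{eq:strict}.
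\end{proof}

\section{Gap bounds}\label{sec:gap}

We now convert these response bounds into bounds on the loads. Fix $w\in\R^n$ and a time $t$. The Doob martingale $M(s)=\langle w,P_{t-s}x(s)\rangle$, $s\le t$, ends at $\langle w,x(t)\rangle$. Define
\[
D_i(s,x)=\langle w,P_s(x+\e_i)-P_sx\rangle .
\]
When bin $i$ gains a ball at time $s$, the martingale jumps by $D_i(t-s,x(s-))$. Therefore
\begin{equation}\label{eq:qv}
\langle M\rangle_t=\int_0^t\sum_i r_i(x(s))\,D_i(t-s,x(s))^2\,ds .
\end{equation}
Both of our bounds come from this identity. We state them in terms of
\[
\Theta(n,m)=\min\big\{(m/n)^{1/4},\ \sqrt n\big\}.
\]

\subsection{Upper bound}

\begin{theorem}\label{thm:upper}
For every $m\ge n$, w.o.p.
\[
\gap(X^{(m)})\le\Theta(n,m)\log^{62}n\qquad\text{and}\qquad\max_i\big|X^{(m)}_{i+1}-X^{(m)}_i\big|\le\log^{55}n .
\]
Moreover, $\E\,\gap(X^{(m)})\le\Theta(n,m)\log^{62}n$.
\end{theorem}

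To handle very large $m$ we use a crude preliminary bound, in the spirit of \cite{PTW}.

\begin{lemma}\label{lem:crude}
For every $m\ge0$, $\ \E\exp\{\gap(X^{(m)})/(8n^{3/2})\}\le32n^3$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
First work in continuous time, with $x(0)=0$ and $1\le t\le n^9$, and write $\Theta=\min\{t^{1/4},\sqrt n\}$. By Theorem~\ref{thm:slopes} with $\rho=\lambda^{25}$, w.o.p.\ all slopes are at most $8\lambda^{27}$ in absolute value up to time $t$. Theorem~\ref{thm:decay} applies to every such state, with $\rho=8\lambda^{27}$ and $\kappa=4096\lambda^{59}$.

Fix a bin $j$ and take $w=\e_j-\frac1n\one$, so that $\sw{w}\le1$ for $\psi(k)=k$. Then $|D_i|\le1$ in every state. In a state $x$ with slopes bounded by $8\lambda^{27}$, \eqref{eq:strict} gives
\begin{equation}\label{eq:D}
D_i(s,x)^2\le\frac{C\kappa}{1+s}\qquad\text{for }0\le s\le n^9 .
\end{equation}
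For bins far from $j$ we have a second bound. Since $|I(s)|$ is a martingale started at $1$,
\[
D_i(s,x)=\Prob\{j\in I(s)\}-1/n .
\]
The ends of the window, lifted to $\Z$, are martingales with unit jumps and jump rates at most $1$. By \eqref{eq:freedman}, w.o.p.\ they stay within $\mu(s)$ of $i$ up to time $s$. Hence $|D_i(s,x)|\le2/n$ whenever the distance from $i$ to $j$ exceeds $\mu(s)$. Combining this with \eqref{eq:D} and $\mu(s)\le\lambda\sqrt{1+s}$, we obtain
\[
\sum_iD_i(s,x)^2\le
\begin{cases}C\lambda\kappa\,(1+s)^{-1/2},& s\le n^2,\\[2pt] Cn\kappa/s,& n^2<s\le n^9.\end{cases}
\]
By \eqref{eq:qv}, w.o.p.\ $\langle M\rangle_t\le C\lambda\kappa\,\Theta^2\le C\lambda^{60}\Theta^2$. Rotational symmetry gives $M(0)=0$. Applying \eqref{eq:freedman} and a union bound over $j$, we conclude that w.o.p.
\begin{equation}\label{eq:cont}
\gap(x(t))\le C\,\Theta\log^{61}n\qquad\text{and}\qquad\max_i|u_i(t)|\le8\lambda^{27}.
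\end{equation}

If $n\le m\le n^{10}$, take $t=m/n$. Exactly $m$ balls arrive by time $t$ with probability at least $cn^{-5}$. Conditioning on this event shows that \eqref{eq:cont} holds w.o.p.\ for $X^{(m)}$.

If $m>n^{10}$, we use path coupling \cite{BD}. By Lemma~\ref{lem:crude}, w.o.p.\ the state $\eta=X^{(m-n^{10})}$ has gap at most $n^3$. Condition on such an $\eta$, and subtract a constant so that its minimum is zero. We can pass from $0$ to $\eta$ by adding at most $n^4$ balls one at a time, and every intermediate vector has slopes in $[-n^3,n^3]$. Run the process from all these vectors with the same clocks. By Theorem~\ref{thm:decay} with $\rho=n^3$, w.o.p.\ each consecutive pair differs by a constant vector at time $n^9$. So \eqref{eq:cont} holds w.o.p.\ at $t=n^9$ for the process started from $\eta$. Conditioning on exactly $n^{10}$ arrivals transfers it to $X^{(m)}$.

Finally, Lemma~\ref{lem:crude} gives $\E\,\gap(X^{(m)})^2\le n^4$. By Cauchy--Schwarz, the event on which \eqref{eq:cont} fails contributes $o(1)$ to the expected gap.
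\end{proof}

\paragraph{Comparison to existing work}
Theorem~\ref{thm:upper} improves the bound of \cite{PTW} on the cycle by a factor of $\sqrt n$, up to logarithms. It gives the greedy rule the same power of $n$ that \cite{ANS} obtained for exact averaging. In that model the response to an extra ball does not depend on the loads. Here it does, and Theorem~\ref{thm:slopes} is what allows us to control it.

\subsection{Lower bound}
The window can never move faster than a simple random walk. This means that an extra ball keeps its effect on slowly varying test vectors $w$ for a long time, so \eqref{eq:qv} can also be bounded from below.

\begin{theorem}\label{thm:lower}
For every $m\ge n$, $\ \E\,\gap(X^{(m)})\ge c\,\Theta(n,m)$.
\end{theorem}

The proof is in Appendix~\ref{app:lower}. Together, Theorems~\ref{thm:upper} and~\ref{thm:lower} show that the expected gap is $n^{1/2+o(1)}$ for all $m\ge n^3$. The polylogarithmic gap achieved in \cite{BF} is therefore out of reach for the greedy rule.

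\section{Proof for bounded slopes}\label{sec:slopes}

This section proves Theorem~\ref{thm:slopes}. We dominate the slopes by those of a steeply tilted process. In the tilted process the loads are nearly monotone, and as long as no slope is negative, the set of load values evolves like a system of independent Poisson particles. Such particles leave no large empty intervals. We show simultaneously that negative slopes are small and rare, and that the load values remain evenly spread.

Reflecting the cycle preserves the dynamics and reverses the signs of the slopes, so it suffices to bound the slopes from above. By Lemma~\ref{lem:order}, we may then assume that every initial slope equals $\rho$. We unroll the cycle by setting $x_i(0)=\rho i$ for $i\in\Z$, and adding each ball for bin $i$ to all the sites $i+kn$, $k\in\Z$. Thus $x_{i+n}=x_i+\rho n$ at all times. Define
\[
z_i(t)=x_i(t)-t,\qquad G_i(t)=\int_0^t\big(1-g(u_i(s))\big)\,ds .
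\]
The function $G_i$ increases only while $u_i\le0$, and it has rate one while $u_i<0$. By \eqref{eq:rate},
\begin{equation}\label{eq:z}
z_i(t)=z_i(0)+G_{i-1}(t)-G_i(t)+M_i(t),
\end{equation}
where $M_i=M_{i+n}$ is a martingale with unit jumps and $d\langle M_i\rangle_t\le2\,dt$. Apply \eqref{eq:freedman} with $a=\mu(s)/4$ on every time interval with integer endpoints, where $s$ is its length. Rounding the endpoints of a general interval outward then shows that the event
\[
\mathcal E=\big\{|M_i(t')-M_i(t)|\le\mu(t'-t)\ \text{ for all $i$ and all }0\le t\le t'\le2n^9\big\}
\]
holds w.o.p. We will use the scales
\[
L=\lambda^2,\qquad B=6L,\qquad W=\lambda^6,\qquad T=\lambda^{24},\qquad K=\rho L .
\]
On $\mathcal E$, each $z_i$ moves by at most $T+\mu(T)\le2T$ during any interval of length $T$ in $[0,2n^9]$. Let $\varphi$ be the standard normal density.

\begin{definition}
A state is \emph{good} if
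\begin{itemize}
\item[(G1)] $u_i\ge-W$ for all $i$, and
\item[(G2)] $L/2\le\sum_{i\in\Z}\varphi\big((z_i-y)/K\big)\le2L$ for all $y\in\R$.
\end{itemize}
\end{definition}

Goodness is unaffected by a common shift of the $z_i$, so it can change only when a ball arrives. The initial state is good, by the Riemann sum bound
\begin{equation}\label{eq:riemann}
\Big|\sum_{i\in\Z}f(\rho i)-\frac1\rho\int f\Big|\le\int|f'| .
\end{equation}
We need two deterministic facts about good states.

\begin{lemma}\label{lem:good}
In a good state: (a) any interval of length $K$ contains at most $B$ of the points $z_i$; (b) among any $B$ consecutive slopes, at least one exceeds $\rho/6$; (c) every slope is at most $8K$.
\end{lemma}

\begin{lemma}\label{lem:occupation}
On $\mathcal E$, if the state at a time $t_1\le n^9$ is good, then for all $i$ and all $s\le T$,
\[
G_i(t_1+s)-G_i(t_1)\le B^2\big(W+2\mu(s)\big).
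\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:slopes}]
Let $\sigma$ be the first time the state is not good. Since $8K=8\lambda^2\rho$, Lemma~\ref{lem:good}(c) reduces the theorem to showing that $\sigma>n^9$ w.o.p. We show that neither (G1) nor (G2) can fail at a time $\sigma\le n^9$.

\medskip\noindent\emph{Step 1: negative slopes stay small.}
Suppose that $\mathcal E$ holds, $\sigma\le n^9$, and $u_i(\sigma)<-W$. Let $t_1<\sigma$ be the last time before $\sigma$ at which $u_i$ jumped from $0$ to $-1$, and put $s=\min\{\sigma-t_1,T\}$. The state at $t_1$ is good, and $u_i<0$ on $[t_1,\sigma]$. Lemma~\ref{lem:occupation} therefore gives
\[
s\le B^2\big(W+2\mu(s)\big)=36\lambda^{10}+72\lambda^{9/2}\sqrt{s+\lambda}.
\]
This forces $s\le C\lambda^{10}<T$, and so $\sigma-t_1\le C\lambda^{10}$. While $u_i<0$, its drift is $r_{i+1}-r_i=g(u_{i+1})+g(u_{i-1})\ge0$. Hence
\[
u_i(\sigma)\ge-1-2\mu(C\lambda^{10})\ge-C\lambda^{11/2}>-W,
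\]
a contradiction.

\medskip\noindent\emph{Step 2: negative slopes are rare.}
Write $u^-=\max\{-u,0\}$. On $\mathcal E$, for any $t_1<\sigma\wedge n^9$, condition (G1) and Lemma~\ref{lem:occupation} give
\begin{equation}\label{eq:rare}
\int_{t_1}^{(t_1+T)\wedge\sigma}u_i^-(s)\,ds\le WB^2\big(W+2\mu(T)\big)\le C\lambda^{45/2}=C\lambda^{-3/2}\,T .
\end{equation}

\medskip\noindent\emph{Step 3: comparison with independent particles.}
Fix integers $t\in[1,n^9]$ and $y$. For $s\le t$ and $\xi\in\R$, define
\[
v=v(s)=\sqrt{K^2+t-s},\qquad f(s,\xi)=\frac Kv\,\varphi\Big(\frac{\xi-y}v\Big),\qquad\Phi(s)=\sum_{i\in\Z}f(s,z_i(s)).
\]
With primes denoting derivatives in $\xi$, we have $\partial_sf+\frac12f''=0$. By \eqref{eq:riemann}, $|\Phi(0)-L|\le1$. We will show that $\Phi$ changes by $o(L)$ up to time $t\wedge\sigma$.

Put $\omega_s(\xi)=\big(1+(\xi-y)^2/v^2\big)^{-1}$. Since $v\ge K$, for $k=1,2,3$ we have
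\begin{equation}\label{eq:envelope}
\sup_{|\xi'-\xi|\le K}|f^{(k)}(s,\xi')|\le CKv^{-k-1}\omega_s(\xi),
\end{equation}
and Lemma~\ref{lem:good}(a) gives
\begin{equation}\label{eq:count}
\sum_{i\in\Z}\omega_s(z_i(s))\le CLv/K\qquad\text{for }s<\sigma .
\end{equation}
Write $\delta f(\xi)=f(s,\xi+1)-f(s,\xi)$. Using \eqref{eq:rate} and summation by parts, the drift of $\Phi$ is
\begin{equation}\label{eq:drift}
\sum_i\Big(\delta f-f'-\tfrac12f''\Big)(z_i)+\sum_i\big(1-g(u_i)\big)\big(\delta f(z_{i+1})-\delta f(z_i)\big).
\end{equation}
By Taylor's theorem, \eqref{eq:envelope} and \eqref{eq:count}, the first sum is at most $CLv^{-3}$ in absolute value. Its integral over $[0,t\wedge\sigma]$ is therefore $O(L/K)$.

In the second sum, the $i$th term vanishes if $u_i>0$, because then $g(u_i)=1$. It also vanishes if $u_i=0$, because then $z_{i+1}=z_i$. By (G1) and \eqref{eq:envelope}, the sum is at most $CKv^{-3}\sum_iu_i^-\,\omega_s(z_i)$ in absolute value. Divide $[0,t\wedge\sigma)$ into intervals of length $T$, the last one possibly shorter. On $\mathcal E$, the quantities $v(s)$ and $\omega_s(z_i(s))$ vary by a bounded factor within each interval, since $2T\le K$. By \eqref{eq:rare} and \eqref{eq:count}, the interval starting at $t_1$ contributes at most $CL\lambda^{-3/2}\,T/v(t_1)^2$ to the integral. Summing over the intervals gives $CL\lambda^{-3/2}\log n=o(L)$.

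It remains to bound the martingale part $N$ of $\Phi$. When bin $i$ gains a ball, $\Phi$ jumps by $\sum_{k\in\Z}\delta f(z_i+k\rho n)$. As a function of $z_i$, this expression is periodic with mean zero. It is therefore bounded by its variation over one period, which is at most $\int|f''|\le CKv^{-2}\le1$. For $s<\sigma$, the absolute values of the $n$ possible jumps sum to at most $CL/v$, by \eqref{eq:envelope} and \eqref{eq:count}. Hence
\[
\langle N\rangle_{t\wedge\sigma}\le C\int_0^tKLv^{-3}\,ds\le CL,
\]
and \eqref{eq:freedman} gives $|N(t\wedge\sigma)|\le C\sqrt{L\lambda}=o(L)$ w.o.p.

The function $\Phi$ is periodic in $y$ with period $\rho n$, so there are at most $n^{13}$ pairs $(t,y)$ to consider. We conclude that w.o.p.
\begin{equation}\label{eq:Phi}
\Phi(t\wedge\sigma)=L+o(L)\qquad\text{uniformly over all integers }t\in[1,n^9]\text{ and }y .
\end{equation}

\medskip\noindent\emph{Step 4: the loads stay evenly spread.}
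Suppose that \eqref{eq:Phi} holds and $\sigma\le n^9$. Given $y'\in\R$, take $t=\lceil\sigma\rceil$ and an integer $y$ with $|y-y'|\le1$. Then $K^2\le v(\sigma)^2\le K^2+1$, and so
\[
\big|f(\sigma,\xi)-\varphi((\xi-y')/K)\big|\le C\omega_\sigma(\xi)/K .
\]
The state at time $\sigma$ is one ball away from a good state, so \eqref{eq:count} still holds there with a larger constant. It follows that $\sum_i\varphi((z_i(\sigma)-y')/K)=L+o(L)$ uniformly in $y'$. Thus (G2) holds at time $\sigma$. By Step 1, so does (G1), which contradicts the definition of $\sigma$.
\end{proof}

\section{Discussion}
We have shown that greedy allocation on the cycle has the conjectured growth and roughness exponents, $1/4$ and $1/2$. The argument combines a sliding window contraction, which holds in every state, with a bound on the slopes, which makes the contraction strict.

Our bounds still differ by a power of $\log n$, which we have not tried to optimize, so we do not prove the sharp estimate $O(\sqrt n)$. Most of the loss comes from bounding each waiting time of the window by the worst case over the whole cycle. Removing it would seem to require control of the typical slope seen from the end of the window. The proof also relies on the fact that a window has only two boundary edges, and the corresponding problem on higher-dimensional tori is not addressed here.

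\appendix
\section{Additional proofs}

\subsection{Proof of the lower bound (Theorem~\ref{thm:lower})}\label{app:lower}

Let $\epsilon>0$ be a small absolute constant, fixed at the end. The constants $c$, $C$ and those implied by $O(\cdot)$ do not depend on it. Set
\[
m_1=\min\{m,\lfloor\epsilon^2n^3\rfloor\},\qquad t=m_1/n\in[1,\epsilon^2n^2],\qquad k_0=\lfloor\epsilon n/\sqrt t\rfloor\ge1 .
\]
Condition on $X^{(m-m_1)}$ and run the continuous-time process from that state. For $1\le k\le k_0$, let $w=w^{(k)}$ have entries $w_j=\cos(2\pi kj/n)$. These vectors are orthogonal to each other and to the constants. They satisfy $\|w\|_2^2=n/2$ and $|w_{j+1}-w_j|\le2\pi\epsilon/\sqrt t$.

We first estimate $D_i$. Start the window of Theorem~\ref{thm:window} at $\{i\}$. Its steps occur at total rate $2(p+q)\le2$, so the number of steps by time $t$ is at most $\min\{S,\Pi\}$. Here $S$ is the number of steps that a simple random walk needs to go from $1$ to $0$, and $\Pi$ is Poisson with mean $2t$. The expected number of steps is therefore at most
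\[
\E\min\{S,2t\}+\E(\Pi-2t)_+\le C\sqrt t .
\]
The process $\langle w,\one_{I(s)}\rangle$ has drift $p(w_{a-1}-w_a)+q(w_{b+1}-w_b)$, which is at most $2\pi\epsilon(p+q)/\sqrt t$ in absolute value. Integrating, we find that in every state $x$,
\[
D_i(s,x)=w_i+O(\epsilon)\qquad\text{for }s\le t .
\]

By \eqref{eq:rate}, any vector $\chi$ satisfies $|\sum_ir_i\chi_i-\sum_i\chi_i|\le\sum_i|\chi_{i+1}-\chi_i|$. Therefore
\begin{equation}\label{eq:weights}
\sum_ir_iw_i=O(\epsilon n),\qquad\sum_ir_iD_i^2=n/2+O(\epsilon n).
\end{equation}
For small $\epsilon$, the martingale in \eqref{eq:qv} thus has jumps of size at most $2$ and satisfies $m_1/4\le\langle M\rangle_t\le m_1$. So $Y=M(t)-M(0)$ has $\E Y^2\ge m_1/4$, and \eqref{eq:freedman} gives $\E Y^4\le Cm_1^2$. By H\"older's inequality,
\[
\E|\langle w,x(t)\rangle|\ge\tfrac12\E|Y|\ge\frac{(\E Y^2)^{3/2}}{2(\E Y^4)^{1/2}}\ge c\sqrt{m_1}.
\]

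Next we return to a fixed number of balls. We can write $x(t)=X^{(m-m_1+J)}$, where $J$ is an independent Poisson variable with mean $m_1$. Each ball changes $\langle w,X\rangle$ by at most $1$, and the conditional mean of this change is $O(\epsilon)$ by \eqref{eq:weights}. Conditioning on $J$ gives
\[
\E\big|\langle w,x(t)-X^{(m)}\rangle\big|\le C\epsilon\,\E|J-m_1|+\E|J-m_1|^{1/2}\le C\epsilon\sqrt{m_1}+m_1^{1/4}.
\]
For small $\epsilon$ and large $n$, it follows that $\E|\langle w^{(k)},X^{(m)}\rangle|\ge c\sqrt{nt}$ for each $k\le k_0$.

Finally, let $\bar x$ denote the mean entry of $x$. By Bessel's inequality and Cauchy--Schwarz,
\[
n\,\gap(x)^2\ge\|x-\bar x\one\|_2^2\ge\frac2{nk_0}\Big(\sum_{k\le k_0}|\langle w^{(k)},x\rangle|\Big)^2 .
\]
Taking square roots and expectations yields $\E\,\gap(X^{(m)})\ge c\sqrt{k_0t/n}\ge c\sqrt\epsilon\,t^{1/4}$. Since $t^{1/4}\ge c\sqrt\epsilon\,\Theta(n,m)$, fixing $\epsilon$ proves the theorem. \qed

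\subsection{Proofs of lemmas}\label{app:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:order}]
Suppose that $u\le u'$ and a clock of edge $i$ rings. If both copies move, or neither does, the order is preserved. Otherwise $g(u_i)<g(u'_i)$, so $u_i<u'_i$. For a left clock only the copy $u'$ moves: $u'_i$ falls by one and $u'_{i-1}$ rises by one. For a right clock only the copy $u$ moves: $u_i$ rises by one and $u_{i+1}$ falls by one. In both cases the order is preserved.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:crude}]
Let $Q=\|x-\bar x\one\|_2$ for the current loads $x$, so that $\gap(x)/2\le Q\le\sqrt n\,\gap(x)$. A ball placed in bin $j$ changes $Q$ by some $\Delta$ with $|\Delta|\le1$, and changes $Q^2$ by at most $2(x_j-\bar x)+1$. Under the greedy rule,
\[
\E[x_j-\bar x\mid x]=-\frac1{2n}\sum_i|u_i|\le-\frac{\gap(x)}n\le-\frac Q{n^{3/2}} .
\]
Put $\alpha=1/(4n^{3/2})$. If $Q\ge n^{3/2}$, concavity of the square root gives $\E[\Delta\mid x]\le1/(2Q)-n^{-3/2}\le-2\alpha$, and hence
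\[
\E[e^{\alpha\Delta}\mid x]\le1+\alpha\E[\Delta\mid x]+\alpha^2\le1-\alpha^2 .
\]
If $Q<n^{3/2}$, then $e^{\alpha(Q+\Delta)}\le2$. Writing $Q_m$ for the value after $m$ balls, we obtain $\E e^{\alpha Q_{m+1}}\le(1-\alpha^2)\E e^{\alpha Q_m}+2$. By induction, $\E e^{\alpha Q_m}\le2/\alpha^2=32n^3$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:good}]
For (a), apply (G2) at the midpoint of the interval, and use $\varphi(1/2)>1/3$.

For (b), part (a) shows that $B+1$ consecutive points cannot lie in an interval of length $K$. So one of the $B$ slopes between them has absolute value larger than $K/B=\rho/6$. This slope is positive, by (G1) and $\rho/6>W$.

For (c), part (b) and (G1) show that any $B$ consecutive slopes have sum at least $\rho/6-BW\ge0$. The sequence is therefore approximately monotone: $z_j\le z_k+BW\le z_k+K$ whenever $j\le k$. If $u_i>8K$, it follows that no point lies within $3K$ of $y=(z_i+z_{i+1})/2$. By (a), the sum in (G2) at this $y$ is at most $2B\sum_{k\ge3}\varphi(k)<L/2$, a contradiction.
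\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:occupation}]
The argument is of the kind used for reflected processes in an orthant \cite{HR}. Write $\Gamma_i(t)=G_i(t)-G_i(t_1)$ and $\gamma_i=\Gamma_i(t_1+s)$. For $t\in[t_1,t_1+s]$, equation \eqref{eq:z}, condition (G1) at time $t_1$, and the event $\mathcal E$ give
\[
u_i(t)\ge-W+2\Gamma_i(t)-\gamma_{i-1}-\gamma_{i+1}-2\mu(s).
\]
If $\gamma_i>0$, there are times $t$ in this interval with $u_i(t)\le0$ and with $\Gamma_i(t)$ arbitrarily close to $\gamma_i$. Hence
\begin{equation}\label{eq:laplace}
2\gamma_i-\gamma_{i-1}-\gamma_{i+1}\le W+2\mu(s).
\end{equation}
If $\gamma_i=0$, then \eqref{eq:laplace} holds as well, since its left side is not positive.

On $\mathcal E$, each slope changes by at most $4T<\rho/6$ during $[t_1,t_1+T]$. A slope that exceeds $\rho/6$ at time $t_1$ therefore stays positive, and $\gamma_i=0$ for that edge. By Lemma~\ref{lem:good}(b), every index $i$ lies between two such edges $j<k$ with $k-j\le B$. By \eqref{eq:laplace}, the sequence
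\[
i\mapsto\gamma_i-\tfrac12\big(W+2\mu(s)\big)(i-j)(k-i)
\]
is convex on $\{j,\dots,k\}$ and vanishes at both ends. It is therefore not positive, and $\gamma_i\le B^2(W+2\mu(s))/8$.
\end{proof}

\end{document}
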